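\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\cc}{{\mathbf c}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Hbold}{{\mathbf H}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Ecal}{{\mathcal E}}
\newcommand{\Fcal}{{\mathcal F}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Pcal}{{\mathcal P}}
\newcommand{\Scal}{{\mathcal S}}
\newcommand{\gfr}{{\mathfrak g}}
\newcommand{\pfr}{{\mathfrak p}}
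\newcommand{\TT}{{\mathsf T}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\avg}{avg}

\title{A Proof of the Cherednik--Philipp Conjecture for Plane Branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cherednik and Philipp conjectured that the motivic superpolynomial of
a unibranch plane curve singularity, which counts torsion-free modules
over a finite field, equals the DAHA superpolynomial of its knot.  We
prove this for every plane branch, in every rank and every
characteristic, and refine it to an identity of symmetric functions.

The main step shows that a toric blow-up acts on module counts by an
operator from the elliptic Hall algebra.  Following the method used by
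Blasiak, Haiman, Morse, Pun and Seelinger for their shuffle theorem, we
lift this statement to infinite series of $\GL_l$ characters, where it
can be proved with the Cauchy identity for non-symmetric
Hall--Littlewood polynomials.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The \emph{Cherednik--Philipp conjecture} \cite{CP1,CP2} predicts that
a knot invariant built from double affine Hecke algebras (DAHA) can be
computed by counting modules over a finite field.

Let $\FF$ be the field with $q$ elements and let $\Ocal=\FF[[s]]$.  A
\emph{plane branch} is a subalgebra $R=\FF[[x,y]]\subseteq\Ocal$ of
finite codimension, where $x,y\in s\Ocal$ and $x\neq0$.  An
$R$-submodule $L\subseteq\Ocal^N$ is \emph{standard} if
$\Ocal L=\Ocal^N$.  There are finitely many of these, since each
contains $\mathfrak c\Ocal^N$, where $\mathfrak c$ is the conductor of
$R$.  The \emph{motivic superpolynomial} of rank $N$ is
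\begin{equation}\label{e:mot}
\Hcal^{\mathrm{mot}}_{R,N}(t,a)=\sum_{L\text{ standard}}
t^{\dim\Ocal^N/L}\prod_{j=N}^{r(L)-1}(1+aq^j),
\qquad r(L)=\dim L/(x,y)L.
\end{equation}

A branch has a sequence of Newton pairs $(m_1,n_1),\ldots,(m_g,n_g)$.
Over the complex numbers these describe its link as an iterated torus
knot.  Cherednik and Danilenko \cite{CD} attached to the pairs a
polynomial $\Hcal^{\mathrm{DAHA}}_N(q,t,a)$, the superpolynomial of
the knot colored by a row of length $N$.  The conjecture asserts that
\begin{equation}\label{e:conj}
\Hcal^{\mathrm{mot}}_{R,N}(t,a)=\Hcal^{\mathrm{DAHA}}_N(q,t,a).
\end{equation}
From the definition \eqref{e:mot} it is not clear that the left side
is polynomial in $q$, or that it is independent of the analytic moduli
of $R$.

In this paper we prove \eqref{e:conj}.  It is a specialization of our
main result (Theorem~\ref{thm:main}), the identity
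\begin{equation}\label{e:main-pre}
\sum_{L\text{ standard}}t^{\dim\Ocal^N/L}\ch(L/xL)
=q^{\delta}\,\TT_{m_1,n_1}\cdots\TT_{m_g,n_g}\,G_N .
\end{equation}
Here $\ch(L/xL)$ is the symmetric function that counts flags of
submodules of $L/xL$, and $G_N$ is the corresponding function for flags
in $\FF^N$.  The operator $\TT_{m,n}$ comes from the action of the
elliptic Hall algebra on symmetric functions, and $\delta$ is an
explicit integer.  These ingredients are defined in
\S\S\ref{s:symmetric}--\ref{s:schiffmann}.

\subsection{Preview of the proof}

Our method comes from \cite{BHMPS}.  There a shuffle theorem is
obtained by first proving an identity of infinite series of $\GL_l$
characters, using a Cauchy identity, and then keeping the polynomial
part.  Our starting point is that such series count lattices.

A toric blow-up of type $(m,n)$ replaces $R$ with a larger branch
$R_1$.  We fix an $R_1$-module $V_0$ and count the $R$-submodules $L$
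that generate it.  Each $L$ is an $\FF[[y]]$-lattice satisfying
$xL\subseteq L$.  If we discard this last condition and record the
relative position of $L$ and $xL$, we get an infinite series of
$\GL_l$ characters $\widehat\Phi$.  Taking the polynomial part restores
the condition.

We compute $\widehat\Phi$ in three steps.  First, it depends only on
one conjugacy class in $\GL_k(\FF)$, where $l=km$, so it defines a
linear map on symmetric functions.  Second, averaging over $x$ turns it
into a trace in the basis of non-symmetric Hall--Littlewood
polynomials.  The Cauchy identity then shows that the map carries
products to shuffle products.  Third, another use of the Cauchy
identity evaluates the map on the algebra generators $G_k$.  The result
is Theorem~\ref{thm:stable}.  Its polynomial part says that the blow-up
acts by a multiple of $\TT_{m,n}$, and \eqref{e:main-pre} follows by
iteration.

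\subsection{Further remarks}

(i) The closest earlier result is that of Kivinen and Tsai \cite{KT}.
Using Shalika germs, they treat the case $N=1$, $t=1$ of
\eqref{e:main-pre} for tamely ramified branches.  The idea of applying
one elliptic Hall algebra operator for each Newton pair appears in
their work.  With the variable $t$ present, the conjecture had been
studied through cell decompositions for special families, which we
review in \S\ref{s:previous}.  To our knowledge it was open for general
branches with two or more Newton pairs, even when $N=1$.

\smallskip

(ii) The proof of Proposition~\ref{prop:rigid} adapts the successive
approximation argument of Goresky, Kottwitz and MacPherson \cite{GKM}.
Averaged lattice counts were used to compute the operator $\nabla$ by
Carlsson and Mellit \cite{CM}.  The relation between Iwahori orbits and
non-symmetric Hall--Littlewood polynomials is well known \cite{Ion}; we
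derive the version we need in \S\ref{ss:iwahori}.

\smallskip

(iii) We do not treat curves with several branches, or the related
conjectures about Hilbert schemes \cite{KTr}.  Our theorem shows that
$\Hcal_N^{\mathrm{DAHA}}$ counts modules when $q$ is a prime power, but
it does not show that the coefficients of the powers of $q$ are
non-negative.

\section{Symmetric functions and series of characters}\label{s:symmetric}

Throughout, $v=q^{-1}$.  We write $\langle b\rangle f$ for the
coefficient of $b$ in $f$, and $(w;q)_r=\prod_{j=0}^{r-1}(1-wq^j)$.
For an integer vector $\gamma$, put $|\gamma|=\sum\gamma_i$ and
$\nu(\gamma)=\sum(i-1)\gamma_i$.

\subsection{Counting flags}\label{ss:flags}

Let $\Lambda$ be the algebra of symmetric functions in
$X=X_1,X_2,\ldots$.  We use the notation of \cite{Mac}, with square
brackets for plethystic substitution.  For an endomorphism $u$ of a
finite-dimensional $\FF$-vector space $A$, define
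\[
\ch(u)=\sum_{A=A_0\supseteq A_1\supseteq\cdots}\ \prod_{i\geq1}X_i^{\dim A_{i-1}/A_i},
\]
summed over $u$-stable flags that end in $0$.  This is a symmetric
function.  It is unchanged if we add a scalar to $u$, multiply $u$ by a
non-zero scalar, or invert $u$.  For a finite $\FF[[y]]$-module $A$ we
write $\ch(A)$ for $\ch(y)$.

If $A$ has type $\lambda$, then
$\ch(A)=q^{\nu(\lambda)}\sum_\mu K_{\mu\lambda}(v)s_\mu$.  In
particular, these functions form a basis of $\Lambda_\QQ$.  They satisfy
\begin{gather}
\langle\ch(A),e_{d_1}\cdots e_{d_r}\rangle
=q^{\sum\binom{d_i}2}\,\#\{A_\bullet:\ \dim A_{i-1}/A_i=d_i,\ yA_{i-1}\subseteq A_i\},\label{e:ch-e}\\
\ch(A)[1-w]=(w;q)_{\dim A/yA}.\label{e:ch-hook}
\end{gather}
These are standard properties of the Hall algebra
\cite[II.4, III.3--III.6]{Mac}.  When $A=\FF^k$ and $y=0$ we get
\[
G_k=(q;q)_k\,h_k[X/(1-q)].
\]
The functions $G_k$ generate the algebra $\Lambda_\QQ$.

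The monomial coefficients of $\ch(u)$, as functions of
$u\in\GL_k(\FF)$, are the permutation characters on partial flags.  We
use two facts about them.
\begin{enumerate}
\item[(S1)] They span the same space as the irreducible characters
occurring in these permutation representations \cite{St}.
\item[(S2)] The average of $\ch(u)$ over a parabolic subgroup $P_\mu$
with block sizes $\mu$ is $h_\mu$.
\end{enumerate}
To see (S2), note that the coefficient of $X^\alpha$ in the average
counts orbits of $P_\mu$ on flags of type $\alpha$.  This number is
$\langle h_\mu,h_\alpha\rangle$.

\subsection{Series}\label{ss:series}

Let $\chi_\lambda(z_1,\ldots,z_l)$ be the irreducible $\GL_l$ character
with highest weight $\lambda\in\ZZ^l$.  The \emph{polynomial part}
$f_{\pol}$ of a formal sum $f$ of these characters consists of the
terms with $\lambda_l\geq0$.  For a Laurent polynomial $\phi$, set
\[
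\Hbold(\phi)=\sum_{w\in S_l}w\Bigl(\frac{\phi}{\prod_{i<j}(1-z_j/z_i)(1-vz_i/z_j)}\Bigr).
\]
We identify this rational function with its expansion in characters on
the compact torus.  By Weyl's formula,
\begin{equation}\label{e:H-coef}
\langle\chi_\lambda\rangle\Hbold(\phi)=\langle z^0\rangle\,\chi_\lambda(z^{-1})\,\phi\,\Delta,
\qquad \Delta=\prod_{i<j}\frac{1-z_i/z_j}{1-vz_i/z_j},
\end{equation}
where $\Delta$ is expanded in powers of the $z_i/z_j$ with $i<j$.  The
substitution $\phi^*=\phi(z_l^{-1},\ldots,z_1^{-1})$ fixes $\Delta$, so
\begin{equation}\label{e:H-star}
\sum_\lambda\chi_\lambda\cdot\langle z^0\rangle\,\chi_\lambda\,\phi\,\Delta=\Hbold(\phi^*).
\end{equation}

Extend $\Hbold$ to power series in $t$, and let $\Acal_l$ be its image.
The \emph{shuffle product} on $\Acal=\bigoplus_l\Acal_l$ is
\[
\Hbold(\phi')*\Hbold(\phi'')=\Hbold\Bigl(\phi'(z_1,\ldots,z_{l'})\,
\phi''(z_{l'+1},\ldots,z_{l'+l''})\prod_{i\leq l'<j}\frac{1-vtz_i/z_j}{1-tz_i/z_j}\Bigr).
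\]
It is well defined because the last factor is symmetric in each group
of variables.

If $\gamma_{i+1}=\gamma_i+1$, then
$\Hbold(z^\gamma)=v\,\Hbold(z^{s_i\gamma})$, as one checks in two
variables.  Therefore, when the entries of $\gamma$ differ by at most
$1$,
\begin{equation}\label{e:straighten}
q^{\nu(\gamma)}\,\Hbold(z^\gamma)\ \text{ is non-zero and does not depend on the order of the entries.}
\end{equation}

\subsection{Non-symmetric Hall--Littlewood polynomials}\label{ss:HL}

Let $\sigma=(\sigma_1,\ldots,\sigma_l)$ be distinct numbers in $[0,1)$,
and let $\tau\in S_l$ have the same relative order.  For
$\alpha\in\ZZ^l$, we write $E^\sigma_\alpha$ and $F^\sigma_\alpha$ for
the Laurent polynomials denoted $E^{\tau^{-1}}_\alpha(z;q)$ and
$F^{\tau^{-1}}_\alpha(z;v)$ in \cite{BHMPS}.  We often omit $\sigma$.
We need only the following properties, from
\cite[\S4.3, Lemma 4.5.1, Theorem 5.1.1]{BHMPS}.

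\begin{enumerate}
\item[(E1)] The $E_\alpha$ form a basis of $\QQ[z^{\pm1}]$.  For
$c\in\ZZ$, those with all $\alpha_i\geq c$ span the same space as the
monomials $z^\alpha$ with all $\alpha_i\geq c$, and likewise for
$\alpha_i\leq c$.  We have $E_\alpha=z^\alpha$ if $\alpha$ is weakly
decreasing, and $F_\alpha=z^\alpha$ if $\alpha$ is weakly increasing.
\item[(E2)] For any $f$,
$\langle E_\beta\rangle f=\langle z^0\rangle\,f\,F_\beta(z^{-1})\,\Delta$.
\item[(E3)] Put $\xi_i=\alpha_i+\sigma_i$, and let $\varepsilon_J$ be
the indicator vector of $J\subseteq\{1,\ldots,l\}$.  Then
\[
e_pE_\alpha=\sum_{|J|=p}q^{-\#\{i<j\,:\ i\in J,\ j\notin J,\ 0<\xi_j-\xi_i<1\}}E_{\alpha+\varepsilon_J}.
\]
\item[(E4)] Split the indices into an initial and a final segment, so
that $\alpha=(\alpha',\alpha'')$, and similarly for $\sigma$ and $z$.
If $\min\alpha'\geq\max\alpha''$, then
$E^\sigma_\alpha=E^{\sigma'}_{\alpha'}(z')E^{\sigma''}_{\alpha''}(z'')$.
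If $\max\alpha'\leq\min\alpha''$, the same holds for $F$.
\item[(E5)] The Cauchy identity holds:
\[
\sum_{\alpha\in\NN^l}t^{|\alpha|}E_\alpha(z)F_\alpha(w)=Z(z;w):=
\frac{\prod_{i<j}(1-vtz_iw_j)}{\prod_{i\leq j}(1-tz_iw_j)}.
\]
\end{enumerate}

Call a linear operator on $\QQ[z^{\pm1}]$ \emph{admissible} if it
commutes with multiplication by symmetric Laurent polynomials.

\begin{lemma}\label{lem:density}
Let $B\subseteq\QQ[z^{\pm1}]$ be a subalgebra with fraction field
$\QQ(z)$.  Two admissible operators that agree on $z^\gamma B$, for
some $\gamma$, are equal.
\end{lemma}

\begin{proof}
Let $K$ be the field of symmetric rational functions.  Both operators
extend $K$-linearly to $\QQ(z)$.  The $K$-span of $B$ is a domain of
finite dimension over $K$, hence a field, hence all of $\QQ(z)$.
\end{proof}

The next lemma is a variant of the winding identity
\cite[Proposition 5.2.2]{BHMPS}.

\begin{lemma}\label{lem:shift}
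Suppose that $\sigma_i+\theta=c_i+\rho_i$ for all $i$, where $\theta$
is real, $c_i\in\ZZ$ and $\rho_i\in[0,1)$.  Then
$E^{\rho}_{\alpha+c}=z^cE^\sigma_\alpha$ and
$F^{\rho}_{\alpha+c}=z^cF^\sigma_\alpha$ for all $\alpha$.
\end{lemma}

\begin{proof}
The coefficients in (E3) depend only on the differences $\xi_j-\xi_i$.
Hence the operator $E^\sigma_\alpha\mapsto E^{\rho}_{\alpha+c}$ is
admissible.  It agrees with multiplication by $z^c$ on $z^\alpha$
whenever $\alpha$ and $\alpha+c$ are weakly decreasing.
Lemma~\ref{lem:density}, with $B$ the span of the dominant monomials,
gives the first identity.  The second follows by the duality (E2).
\end{proof}

\section{The Schiffmann algebra}\label{s:schiffmann}

In this section $v=q^{-1}$ and $t$ are indeterminates.  They play the
roles of $q$ and $t$ in \cite[\S3]{BHMPS}, whose conventions we follow.

\subsection{The operators $\TT_{m,n}$}

The elliptic Hall algebra, or Schiffmann algebra, $\Ecal$ contains a
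copy $\Lambda(X^{m,n})$ of $\Lambda$ for each coprime pair $(m,n)$, and
it acts on $\Lambda$.  For coprime $m,n>0$ and $M=(1-v)(1-t)$, define
\[
\TT_{m,n}f=\omega\bigl((\omega f)[-MX^{m,n}]\cdot1\bigr).
\]
This operator multiplies degrees by $n$.  The rule
$\nabla f(X^{m,n})\nabla^{-1}=f(X^{m+n,n})$ of
\cite[Lemma 3.4.1]{BHMPS} gives $\TT_{m,1}=\omega\nabla^m\omega$ and
\begin{equation}\label{e:merge}
\TT_{m,1}\TT_{m',n'}=\TT_{m'+mn',\,n'}.
\end{equation}

Put $b_j=\lceil jn/m\rceil-\lceil(j-1)n/m\rceil$ for $1\leq j\leq m$.
Let $\bb(k)$ consist of $k$ consecutive copies of $(b_1,\ldots,b_m)$,
and let $\bb[k]=(b_1^k,\ldots,b_m^k)$ be obtained by repeating each
entry $k$ times.  Define
\begin{equation}\label{e:delta}
\delta_{m,n}(k)=\nu(\bb(k))=\tfrac12k(m-1)(n-1)+mn\tbinom k2,
\qquad
K_d=\frac{\prod_{j>i+d}(1-vtz_i/z_j)}{\prod_{j\geq i+d}(1-tz_i/z_j)}.
\end{equation}

\begin{prop}[{\cite{SV2,Neg,BHMPS,LLT}}]\label{prop:eta}
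There is an algebra homomorphism $\eta=\eta_{m,n}$ from
$\Lambda_{\QQ[v^{\pm1},t]}$ to $(\Acal,*)$, sending degree $k$ into
$\Acal_{km}$, with the following properties.
\begin{enumerate}
\item[(i)] $\eta(h_k)=\Hbold(z^{\bb(k)}K_1)$.
\item[(ii)] If $f$ has degree $k$, then $\TT_{m,n}f$ involves only
Schur functions with at most $l=km$ rows, and
$(\TT_{m,n}f)(z_1,\ldots,z_l)=\eta(f)_{\pol}$.
\item[(iii)] $\eta(G_k)=\pm v^it^j\,\Hbold(z^{\bb[k]}K_k)$ for some
integers $i,j$.
\end{enumerate}
\end{prop}

Here $\eta(f)$ is the element of the shuffle algebra that represents
$(\omega f)[-MX^{m,n}]$.  Parts (i) and (ii) are stated in this form in
\cite[Propositions 3.5.1, 3.5.2, 3.6.1]{BHMPS}.  Part (iii) is
\cite[Theorem 8.3.1]{LLT} for the tuple of $k$ single boxes of equal
content, with equal offsets.  The LLT polynomial of this tuple is
$v^{\binom k2}\omega G_k$, and its $(m,n)$ Catalanimal is the series in
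(iii).  By (i), we may specialize $q$ to a prime power in all these
formulas.

\begin{cor}\label{cor:eta-G}
We have
$q^{\delta_{m,n}(k)}\eta(G_k)=q^{\nu(\bb[k])}\Hbold(z^{\bb[k]}K_k)$.
\end{cor}

\begin{proof}
At $t=0$, part (i) gives $\eta(h_\mu)=\Hbold(z^{\bb(k)})$ for every
partition $\mu$ of $k$.  Thus $\eta(f)|_{t=0}=f[1]\,\Hbold(z^{\bb(k)})$
when $f$ has degree $k$ and does not involve $t$.  Since $G_k[1]=1$,
\eqref{e:straighten} shows that the two sides agree and are non-zero at
$t=0$.  This determines the monomial in (iii).
\end{proof}

\subsection{Superpolynomials}\label{ss:super}

Fix coprime pairs $(m_1,n_1),\ldots,(m_g,n_g)$ and $N\geq1$.  The
construction of \cite{CD} starts with the Macdonald polynomial
$P_{(N)}(q,t)$, viewed as an element of the spherical DAHA of $\GL_d$.
For $i=g,\ldots,1$, one applies an element of $\SL_2(\ZZ)$ with first
column $(n_i,m_i)$ and lets the result act on $1$.  One then evaluates
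at $(1,t,\ldots,t^{d-1})$, divides by the value of $P_{(N)}$, and
removes a monomial factor to make the constant term $1$.  The answer
depends on $d$ only through $a=-t^d$.

The spherical DAHA is an $\SL_2(\ZZ)$-equivariant quotient of $\Ecal$
\cite{SV1}.  When the alphabet of $d$ variables is written as
$X/(1-t)$, the polynomial $P_{(N)}$ becomes a multiple of $G_N$, the
$i$-th step becomes a monomial multiple of $\TT_{m_i,n_i}$, and the
evaluation becomes $X=1-t^d$; see \cite{GN,KT}.  We work with the
resulting formula.

\begin{defn}\label{def:daha}
Let $\delta=\sum_{i=1}^g\delta_{m_i,n_i}(Nn_{i+1}\cdots n_g)$.  The
\emph{DAHA superpolynomial} is
\[
\Hcal^{\mathrm{DAHA}}_N(q,t,a)=q^\delta\,
\frac{(\TT_{m_1,n_1}\cdots\TT_{m_g,n_g}G_N)[1-w]}{(w;q)_N}\bigg|_{w=-a}.
\]
\end{defn}

Corollary~\ref{cor:conj} will confirm that $q^\delta$ is the correct
normalizing factor, since \eqref{e:mot} equals $1$ at $t=a=0$.

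\section{Lattices}\label{s:lattices}

From now on $q=|\FF|$.  In this section $V$ is a vector space of
dimension $l$ over $\FF((y))$.  A \emph{lattice} is a free
$\FF[[y]]$-submodule of rank $l$.

\subsection{The series of a pair of lattices}

Let $\Scal$ be the $\QQ$-vector space with a basis $\one_L$ indexed by
lattices.  Define Hecke operators by
\[
e_p\cdot\one_L=q^{\binom p2}\sum_{\substack{yL\subseteq L'\subseteq L\\ \dim L/L'=p}}\one_{L'}.
\]
They commute with one another \cite[II.4, V.2]{Mac} and with $\GL(V)$.
Moreover, $e_l$ is invertible and $e_p=0$ for $p>l$.  So symmetric
Laurent polynomials in $l$ variables act on $\Scal$.  Define
\[
[L,L']=\sum_\lambda\chi_\lambda\cdot\langle\one_{L'}\rangle(\chi_\lambda\cdot\one_L).
\]

\begin{lemma}\label{lem:pair}
If $L'\subseteq L$, then $\ch(L/L')$ involves only Schur functions with
at most $l$ rows, and $[L,L']_{\pol}=\ch(L/L')(z_1,\ldots,z_l)$.
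Otherwise $[L,L']_{\pol}=0$.  In all cases,
$[L,yL']=q^{\binom l2}z_1\cdots z_l\,[L,L']$.
\end{lemma}

\begin{proof}
By \eqref{e:ch-e}, for every $f\in\Lambda$ the coefficient
$\langle\one_{L'}\rangle(f\cdot\one_L)$ equals
$\langle\ch(L/L'),f\rangle$ if $L'\subseteq L$, and equals $0$
otherwise.  Take $f=s_\lambda$.  The last assertion follows from
$e_l\cdot\one_L=q^{\binom l2}\one_{yL}$.
\end{proof}

\subsection{Iwahori orbits}\label{ss:iwahori}

Choose a topological $\FF$-basis $(f_p)_{p\in\ZZ}$ of $V$ with
$yf_p=f_{p+l}$.  The \emph{order} of a non-zero vector is the least $p$
that occurs in its expansion.  The Iwahori subgroup $I\subset\GL(V)$
consists of the elements that preserve orders.

Let $\sigma$ be any arrangement of $0,1/l,\ldots,(l-1)/l$.  For
$\alpha\in\ZZ^l$, put $\xi_i=\alpha_i+\sigma_i$.  Let $O_\alpha$ be the
set of lattices whose orders form the set $\bigcup_i(l\xi_i+l\NN)$.  The
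$O_\alpha$ are the $I$-orbits of lattices, and they are finite.  The
vectors $[\alpha]=|O_\alpha|^{-1}\sum_{L\in O_\alpha}\one_L$ form a
basis of $\Scal^I$.  Set
\begin{equation}\label{e:phi}
\varphi(\alpha)=\sum_{i<j}\bigl(\alpha_i+\max(0,\lfloor\xi_j-\xi_i\rfloor)\bigr).
\end{equation}

\begin{prop}\label{prop:iwahori}
The isomorphism $\Scal^I\to\QQ[z^{\pm1}]$ given by
$[\alpha]\mapsto q^{-\varphi(\alpha)}E^\sigma_\alpha$ commutes with the
action of symmetric Laurent polynomials.
\end{prop}

\begin{proof}
Let $L\in O_\alpha$.  Orders induce a complete flag in $L/yL$, with
steps at the numbers $l\xi_i$.  A lattice $L'$ between $yL$ and $L$
lies in $O_{\alpha+\varepsilon_J}$ exactly when $L'/yL$ has its pivots
at the indices outside $J$.  Counting points in this Schubert cell
gives
\[
e_p\cdot[\alpha]=\sum_{|J|=p}q^{\binom p2+\#\{(i,j)\,:\ i\notin J,\ j\in J,\ \xi_j>\xi_i\}}[\alpha+\varepsilon_J].
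\]
Fix $i<j$ and put $D=\xi_j-\xi_i$.  The pair contributes as follows to
the exponent above and to
$\varphi(\alpha+\varepsilon_J)-\varphi(\alpha)$.  Here $\mathbb 1(P)$
is $1$ if $P$ holds and $0$ otherwise.
\[
\renewcommand{\mathbb}[1]{\mathbf{#1}}
\begin{array}{l|cccc}
J\cap\{i,j\}&\emptyset&\{i,j\}&\{j\}&\{i\}\\\hline
\text{exponent}&0&1&\mathbb 1(D>0)&\mathbb 1(D<0)\\
\text{change in }\varphi&0&1&\mathbb 1(D>0)&1-\mathbb 1(D>1)
\end{array}
\]
The first row minus the second is $-1$ when $i\in J$, $j\notin J$ and
$0<D<1$, and it is zero otherwise.  Hence the vectors
$q^{\varphi(\alpha)}[\alpha]$ satisfy (E3).
\end{proof}

\subsection{Traces}

For an admissible operator $A$ on $\QQ[z^{\pm1}]$, define
\[
\Tr(A)=\sum_\lambda\chi_\lambda\sum_{\alpha\in\NN^l}t^{|\alpha|}\,
\langle E_\alpha\rangle(\chi_\lambda AE_\alpha).
\]

\begin{prop}\label{prop:trace}
The series $\Tr(A)$ lies in $\Acal_l$ and is independent of $\sigma$.
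If $A'$ and $A''$ are admissible operators in the first $l'$ and the
last $l''=l-l'$ variables, then $\Tr(A'\otimes A'')=\Tr(A'')*\Tr(A')$.
\end{prop}

\begin{proof}
Let $\phi_A$ be obtained by applying $A$ to $Z(z;w)$ in the variables
$z$, and then setting $w_i=z_i^{-1}$.  By (E5),
$\phi_A=\sum_{\alpha\in\NN^l}t^{|\alpha|}(AE_\alpha)(z)F_\alpha(z^{-1})$.
Now (E2) and \eqref{e:H-star} give $\Tr(A)=\Hbold(\phi_A^*)$, which
proves the first assertion.  For the second, write
\[
Z(z;w)=Z(z';w')\,Z(z'';w'')\prod_{i\leq l'<j}\frac{1-vtz_iw_j}{1-tz_iw_j}.
\]
The last factor is symmetric in $z'$ and does not involve $z''$, so it
commutes with $A'\otimes A''$.  Therefore
\[
\phi_{A'\otimes A''}=\phi_{A'}(z')\,\phi_{A''}(z'')\prod_{i\leq l'<j}\frac{1-vtz_i/z_j}{1-tz_i/z_j}.
\]
Applying the substitution $\phi\mapsto\phi^*$ exchanges the two groups
of variables and gives the result.
\end{proof}

\section{The blow-up theorem}\label{s:blowup}

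Fix coprime positive integers $m$ and $n$.

\subsection{Frames}\label{ss:frames}

\begin{defn}
An \emph{$(m,n)$-frame of rank $k$} is an $\FF$-vector space $V$ with a
complete, separated, exhaustive decreasing filtration $(V_i)_{i\in\ZZ}$
and commuting automorphisms $x,y$, such that
\[
\dim V_i/V_{i+1}=k,\qquad xV_i=V_{i+n},\qquad yV_i=V_{i+m}.
\]
\end{defn}

A frame has dimension $kn$ over $\FF((x))$ and dimension $l=km$ over
$\FF((y))$.  As before, lattices are $\FF[[y]]$-lattices.  A subspace is
\emph{bounded} if it lies between two of the $V_i$.

Choose integers $i_0,j_0$ with $i_0n+j_0m=1$, and put
\begin{equation}\label{e:toric}
\varpi=x^{i_0}y^{j_0},\quad u=y^nx^{-m},\qquad\text{so that}\qquad
x=\varpi^nu^{-j_0},\quad y=\varpi^mu^{i_0}.
\end{equation}
Then $\varpi V_i=V_{i+1}$ and $uV_i=V_i$.  The \emph{reduction} of the
frame is the automorphism $\bar u$ induced by $u$ on $V_0/V_1$.  Its
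conjugacy class determines $\gr V$, with the induced operators $\bar x$
and $\bar y$, up to isomorphism.

For a lattice $L$, let $L^+$ be the smallest subspace that contains $L$
and is stable under $\varpi$ and $u^{\pm1}$.  We call $L$
\emph{generating} if $L^+=V_0$.  By Nakayama's lemma, this means that
$L\subseteq V_0$ and that the image of $L$ generates $V_0/V_1$ under
$\bar u$.  Define
\[
\Phi(V)=\sum_{\substack{L\text{ generating}\\ xL\subseteq L}}t^{\dim V_0/L}\ch(L/xL),
\qquad
\widehat\Phi(V)=\sum_{L\text{ generating}}t^{\dim V_0/L}\,[L,xL].
\]
Each power of $t$ involves finitely many lattices.  By
Lemma~\ref{lem:pair}, $\widehat\Phi(V)_{\pol}=\Phi(V)(z_1,\ldots,z_l)$,
and this determines $\Phi(V)$.

\begin{lemma}\label{lem:lift}
Let $w$ be $x$ or $y$.  The group of filtered $\FF((w))$-linear
automorphisms of $V$ that are trivial on $\gr V$ acts transitively on
the chains of bounded subspaces
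$L_0\supseteq L_1\supseteq\cdots\supseteq L_r=wL_0$ with a given
associated graded chain.
\end{lemma}

\begin{proof}
Choose homogeneous elements of $\gr V$ that induce bases of the
quotients $\gr L_{j-1}/\gr L_j$, and lift them to the spaces $L_{j-1}$.
Doing this for two chains gives two $\FF((w))$-bases of $V$ with the
same leading terms.  The linear map taking one basis to the other has
the required properties.
\end{proof}

\subsection{Dependence on the reduction}

\begin{prop}\label{prop:rigid}
The series $\Phi(V)$ and $\widehat\Phi(V)$ depend only on the conjugacy
class of $\bar u$.
\end{prop}

\begin{proof}
We start with $\Phi(V)$.  Its coefficients count chains
$L_0\supseteq\cdots\supseteq L_r=xL_0$ of bounded $y$-stable subspaces
with $L_0$ generating.  The associated graded chain $\bar L_\bullet$
determines the weight of a chain, and whether $L_0$ is generating.  Fix
a $\bar y$-stable graded chain $\bar L_\bullet$ such that $\bar L_0$
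generates $\gr V_0$ under $\bar\varpi$ and $\bar u^{\pm1}$.  We show
that the number of its $y$-stable lifts depends only on $\gr V$ and
$\bar L_\bullet$.

Identify $V$ with the completion of $\gr V$ as a filtered
$\FF((x))$-vector space.  Its algebra $\gfr$ of $\FF((x))$-linear
endomorphisms then has finite-dimensional homogeneous components
$\gfr_d$.  The element $y\in\gfr$ is $\bar y\in\gfr_m$ plus terms of
higher degree.  Let $\pfr\subset\gfr$ be the subalgebra preserving
$\bar L_\bullet$.  We claim that
\begin{equation}\label{e:onto}
[\bar y,-]\colon\gfr_d/\pfr_d\longrightarrow\gfr_{m+d}/\pfr_{m+d}
\quad\text{is surjective for }d>0.
\end{equation}

The constant term in $x$ of the trace form is an invariant perfect
pairing between $\gfr_d$ and $\gfr_{-d}$.  In a homogeneous basis
adapted to $\bar L_\bullet$, the algebra $\pfr$ is described by
conditions $\ord_x(\zeta_{ij})\geq d_{ij}$ on matrix entries, where
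$d_{ij}+d_{ji}\leq1$.  Its orthogonal complement is described by
$\ord_x(\zeta_{ij})\geq1-d_{ji}$, so $\pfr^\perp\subseteq\pfr$.

Suppose that $\zeta\in\gfr_{-m-d}$ is orthogonal to $\pfr$ and to
$[\bar y,\gfr_d]$.  Then $\zeta$ preserves $\bar L_0$ and commutes with
$\bar y$.  It also commutes with $\bar x$, hence with $\bar\varpi$ and
$\bar u$, so it preserves $\gr V_0$.  Having negative degree, it must
kill the degree zero part of $\gr V$.  Since it commutes with
$\bar\varpi$, it is zero.  This proves \eqref{e:onto}.

Choose a complement $C_d$ to $\pfr_d$ in $\gfr_d$.  We have $C_d=0$ for
large $d$.  By Lemma~\ref{lem:lift}, each lift of $\bar L_\bullet$ is
$h\bar L_\bullet$ for a unique $h=1+\sum_{d>0}\zeta_d$ with
$\zeta_d\in C_d$.  The lift is $y$-stable if and only if
$h^{-1}yh\in\pfr$.  The component of $h^{-1}yh$ in degree $m+d$ is
$[\bar y,\zeta_d]$ plus an expression in $y$ and
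$\zeta_1,\ldots,\zeta_{d-1}$.  By \eqref{e:onto}, there are exactly
$q^{\dim C_d-\dim C_{m+d}}$ choices for $\zeta_d$, whatever the earlier
choices were.  So the number of $y$-stable lifts is
$q^{\dim C_1+\cdots+\dim C_m}$, which has the required form.

Now replace $x$ with $xy^j$, where $j\geq0$.  This gives an
$(m,n+jm)$-frame with the same $u$ and the same generating lattices.
By Lemma~\ref{lem:pair}, it multiplies $\widehat\Phi(V)$ by
$(q^{\binom l2}z_1\cdots z_l)^j$.  Any given coefficient of
$\widehat\Phi(V)$ thus moves into the polynomial part for large $j$,
where the first case applies.
\end{proof}

The functions $\ch(\bar u)$ for unipotent classes $\bar u$ form a basis
of $\Lambda_\QQ$.  We may therefore define a $\QQ[[t]]$-linear map on
symmetric functions, again denoted $\widehat\Phi$, by
\[
\widehat\Phi(\ch(\bar u))=\widehat\Phi(V)\qquad(\bar u\text{ unipotent}).
\]

\subsection{Averaging}\label{ss:average}

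We now fix $V$, $y$ and $(f_p)$ as in \S\ref{ss:iwahori}, with $l=km$,
and let $x$ vary.  Let $V_i$ consist of $0$ and the vectors of order at
least $ik$.  The basis identifies each $V_i/V_{i+1}$ with $\FF^k$.  Let
$\Pcal\subset\GL(V)$ be the stabilizer of all the $V_i$, and let
$\Pcal_+$ be its subgroup acting trivially on $\gr V$.  Thus
$\Pcal/\Pcal_+=\GL_k(\FF)^m$.  Define $\Pi f_p=f_{p+kn}$.

Every $x\in\Pi\Pcal$ makes $V$ a frame.  If $x=\Pi p$, and $p$ induces
$g_i$ on $V_i/V_{i+1}$, then
\begin{equation}\label{e:norm}
\bar u^{-1}=g_{(m-1)n}\cdots g_ng_0.
\end{equation}
The indices here run once through the residues modulo $m$.  For a
$\Pcal$-stable set $\Lcal$ of lattices in $V_0$, put
\[
\Psi_\Lcal(x)=\avg_{p\in\Pcal_+}\ \sum_{L\in\Lcal}t^{\dim V_0/L}\,[L,xpL].
\]
Averages are taken with respect to Haar measure.  We write $\Psi$ when
$\Lcal$ contains all lattices in $V_0$.

\begin{lemma}\label{lem:class}
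There is a linear map $\Theta_\Lcal$ such that
$\Psi_\Lcal(x)=\Theta_\Lcal(\ch(\bar u))$ for all $x\in\Pi\Pcal$.  If
$L+V_1=V_0$ for every $L\in\Lcal$, then $\Psi_\Lcal$ is constant.
\end{lemma}

\begin{proof}
If two elements of $\Pi\Pcal$ have conjugate reductions, then their
associated graded frames are isomorphic.  Hence their $\Pcal_+$-cosets
are conjugate under $\Pcal$.  So $\Psi_\Lcal$ is a class function of
$\bar u$.

To study this function, take $x=\Pi p_g$, where $p_g$ has image
$(g,1,\ldots,1)$ in $\GL_k(\FF)^m$.  Then $\bar u=g^{-1}$.  Let
$W_i\subseteq\FF^k$ be the degree $i$ part of $\gr L$.  By
Lemma~\ref{lem:lift}, the orbit $p_g\Pcal_+L$ depends on $g$ only
through the partial flag $(gW_{im})_{i\in\ZZ}$.  The same is then true
of the contribution of $L$ to $\Psi_\Lcal(x)$.

Each coefficient of $\Psi_\Lcal$ is thus a sum of matrix coefficients
of permutation representations on partial flags.  Being a class
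function, it is a linear combination of the irreducible characters
occurring in them.  Now (S1) gives the first assertion.  If
$L+V_1=V_0$, then the flag $(W_{im})$ is trivial, which gives the
second.
\end{proof}

Write $\Theta$ for the map attached to $\Psi$.

\begin{prop}\label{prop:plethysm}
For every $f\in\Lambda$ we have
$\Theta(f)=\widehat\Phi\bigl(f[X/(1-t)]\bigr)$.
\end{prop}

\begin{proof}
Let $x\in\Pi\Pcal$ have unipotent reduction.  Group the lattices
$L\subseteq V_0$ according to $Q=L^+$.  The filtration $\varpi^iQ$
makes $V$ a frame whose generating lattices are those with $L^+=Q$.
Its reduction is unipotent, because $u-1$ is topologically nilpotent.
Therefore
\[
\sum_{L\subseteq V_0}t^{\dim V_0/L}[L,xL]=\widehat\Phi(U(x)),\qquad
U(x)=\sum_Qt^{\dim V_0/Q}\ch(u|_{Q/\varpi Q}),
\]
where $Q$ runs over lattices in $V_0$ that are stable under $\varpi$
and $u^{\pm1}$.  It remains to prove that
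\begin{equation}\label{e:U}
\avg_{p\in\Pcal_+}U(xp)=\ch(\bar u)[X/(1-t)].
\end{equation}

We work in the variables $X_1,\ldots,X_r$.  By \eqref{e:toric}, a
lattice $Q$ together with a $u$-stable flag of length $r$ in
$Q/\varpi Q$ is the same as a decreasing chain of lattices
$(Q_j)_{j\in\ZZ}$ such that
\[
Q_0\subseteq V_0,\qquad yQ_j=Q_{j+rm},\qquad xQ_j=Q_{j+rn}.
\]
Fix a graded chain $\bar Q_\bullet$ satisfying these conditions for
$\bar x$ and $\bar y$.  By Lemma~\ref{lem:lift}, its lifts satisfying
the first two conditions form one finite $\Pcal_+$-orbit $O$.  If
$Q_\bullet\in O$, then the chain $(x^{-1}Q_{j+rn})_j$ is also in $O$.
The third condition holds for $xp$ exactly when $p$ sends the first of
these chains to the second.  This has probability $1/|O|$.  So each
graded chain has, on average, exactly one lift.

A graded chain is determined by the degree zero parts $U_j$ of the
$\bar Q_j$, since the degree $i$ part of $\bar Q_j$ is
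$\bar\varpi^iU_{j-ri}$.  The $U_j$ form an arbitrary decreasing chain
of $\bar u$-stable subspaces with $U_r=0$ and $U_j=\FF^k$ for $j\ll0$.
The weight of the chain is
\[
\prod_{i\geq0}\prod_{j=1}^r(t^iX_j)^{\dim U_{j-1-ri}/U_{j-ri}}.
\]
Summing gives $\ch(\bar u)$ evaluated on the alphabet $\{t^iX_j\}$,
which is \eqref{e:U}.
\end{proof}

\subsection{Products}

\begin{prop}\label{prop:product}
The map $\widehat\Phi$ takes values in $\Acal$.  For $f'$ and $f''$
homogeneous of degrees $k'$ and $k''$,
\[
\widehat\Phi(f'f'')=q^{mnk'k''}\,\widehat\Phi(f'')*\widehat\Phi(f').
\]
\end{prop}

\begin{proof}
Since $f\mapsto f[X/(1-t)]$ is an algebra automorphism,
Proposition~\ref{prop:plethysm} shows that it is enough to prove both
assertions for $\Theta$.  By linearity, we need only consider the
functions $h_\mu$, where $\mu$ is a composition.

Let $\Pcal_\mu\supseteq I$ be the inverse image of $P_\mu^m$ in
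$\Pcal$.  It is normalized by $\Pi$.  If $x$ is uniform in
$\Pi\Pcal_\mu$, then $\bar u$ is uniform in $P_\mu$ by \eqref{e:norm}.
So (S2) gives
\[
\Theta(h_\mu)=\avg_{x\in\Pi\Pcal_\mu}\ \sum_{L\subseteq V_0}t^{\dim V_0/L}[L,xL].
\]
Let $A_\mu$ be the average of the operators $x^{-1}$ on $\Scal$, for
$x\in\Pi\Pcal_\mu$.  It commutes with the Hecke operators, has image in
$\Scal^I$, and satisfies $A_\mu\one_L=A_\mu[\alpha]$ for
$L\in O_\alpha$.  Hence
\[
\sum_{L\in O_\alpha}\avg_x\,\langle\one_{xL}\rangle(\chi_\lambda\cdot\one_L)
=\sum_{L\in O_\alpha}\langle\one_L\rangle(\chi_\lambda\cdot A_\mu[\alpha])
=\langle[\alpha]\rangle(\chi_\lambda\cdot A_\mu[\alpha]).
\]
A lattice in $O_\alpha$ lies in $V_0$ if and only if $\alpha\in\NN^l$,
and its codimension is then $|\alpha|$.  Using
Proposition~\ref{prop:iwahori} to regard $A_\mu$ as an admissible
operator on $\QQ[z^{\pm1}]$, we conclude that
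\begin{equation}\label{e:Theta-trace}
\Theta(h_\mu)=\Tr(A_\mu).
\end{equation}
In particular, $\Theta(h_\mu)\in\Acal_l$.

Now let $\mu=(\mu',\mu'')$, with $|\mu'|=k'$ and $|\mu''|=k''$.  Write
$V=V'\oplus V''$, where $V'$ is spanned by the $f_p$ with
$p\bmod k\in\{0,\ldots,k'-1\}$ and $V''$ by the remaining $f_p$.  After
renumbering their bases in order, $V'$ and $V''$ are spaces of the same
kind as $V$, of dimensions $l'=k'm$ and $l''=k''m$.  The operator $\Pi$
restricts to the corresponding operator on each.  Choose $\sigma$ so
that the residues belonging to $V'$ come first.  Then
$L'\oplus L''\in O_{(\alpha',\alpha'')}$ whenever $L'\in O_{\alpha'}$
and $L''\in O_{\alpha''}$.

We have $\Pcal_\mu=I\cdot(\Pcal_{\mu'}\times\Pcal_{\mu''})$.  Computing
$A_\mu$ on a lattice $L'\oplus L''$ therefore gives
\begin{equation}\label{e:split}
\langle[\beta',\beta'']\rangle A_\mu[\alpha',\alpha'']
=\bigl(\langle[\beta']\rangle A_{\mu'}[\alpha']\bigr)
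\bigl(\langle[\beta'']\rangle A_{\mu''}[\alpha'']\bigr).
\end{equation}
Since $x^{-1}V_0=V_{-n}$, a non-zero coefficient in \eqref{e:split}
requires
\[
|\beta'|=|\alpha'|-k'n,\qquad\min\beta'\geq\min\alpha'-n,\qquad\max\beta''\leq\max\alpha''.
\]

Suppose that $\min\alpha'>n$ and $\max\alpha''\leq0$.  Then $\alpha$
and all the $\beta$ that occur are weights $\gamma$ with
$\min\gamma'>\max\gamma''$.  For such a weight, (E4) and \eqref{e:phi}
give
\[
E_\gamma=E_{\gamma'}(z')E_{\gamma''}(z''),\qquad
\varphi(\gamma)=\varphi(\gamma')+\varphi(\gamma'')+l''|\gamma'|.
\]
So \eqref{e:split} becomes
$A_\mu E_\alpha=q^{l''k'n}(A_{\mu'}\otimes A_{\mu''})E_\alpha$.  By
(E1), these $E_\alpha$ span $(z_1\cdots z_{l'})^{n+1}B$, where
$B=\QQ[z_1,\ldots,z_{l'},z_{l'+1}^{-1},\ldots,z_l^{-1}]$.
Lemma~\ref{lem:density} now yields
$A_\mu=q^{mnk'k''}A_{\mu'}\otimes A_{\mu''}$.  The result follows from
\eqref{e:Theta-trace} and Proposition~\ref{prop:trace}.
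\end{proof}

\subsection{Trivial reduction}

The next computation follows the proof of \cite[Theorem 5.3.1]{BHMPS},
with a shift by $k$ variables in place of a shift by one.

\begin{prop}\label{prop:trivial}
We have $\widehat\Phi(G_k)=q^{\nu(\bb[k])}\Hbold(z^{\bb[k]}K_k)$.
\end{prop}

\begin{proof}
If $\bar u=1$, the generating lattices form the set $\Lcal$ of lattices
$L$ with $L+V_1=V_0$.  By Proposition~\ref{prop:rigid},
$\widehat\Phi(G_k)=\Psi_\Lcal(\Pi)$.  By Lemma~\ref{lem:class}, this
equals the average of $\Psi_\Lcal$ over $\Pi I$.

Divide the indices $1,\ldots,l$ into $m$ consecutive blocks of size
$k$.  For $i=(j-1)k+r$, where $1\leq j\leq m$ and $1\leq r\leq k$, set
\[
\sigma_i=\frac{jn}m-\Bigl\lfloor\frac{jn}m\Bigr\rfloor+\frac{r-1}l,\qquad
c_i=\Bigl\lfloor\frac{jn}m\Bigr\rfloor-\Bigl\lfloor\frac{(j-1)n}m\Bigr\rfloor .
\]
The vector $\cc=(c_1,\ldots,c_l)$ is the reverse of $\bb[k]$.  Reading
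indices modulo $l$, we have
\begin{equation}\label{e:wind}
\sigma_i+n/m=c_{i+k}+\sigma_{i+k}.
\end{equation}
The last block corresponds to the orders $0,\ldots,k-1$.  Hence $\Lcal$
is the union of the orbits $O_\alpha$ with $\alpha=(\gamma,0^k)$ and
$\gamma\in\NN^{l-k}$.  By \eqref{e:wind}, $\Pi O_\alpha=O_\beta$, where
$\beta=\cc+(0^k,\gamma)$.

For $L\in O_\alpha$ and $x$ uniform in $\Pi I$, the lattice $xL$ is
uniform in $O_\beta$.  Since $|O_\alpha|=|O_\beta|$,
Proposition~\ref{prop:iwahori} gives
\begin{equation}\label{e:LLT}
\langle\chi_\lambda\rangle\widehat\Phi(G_k)
=\sum_\gamma t^{|\gamma|}\langle[\beta]\rangle(\chi_\lambda\cdot[\alpha])
=\sum_\gamma t^{|\gamma|}q^{\varphi(\beta)-\varphi(\alpha)}\langle E_\beta\rangle(\chi_\lambda E_\alpha).
\end{equation}

We claim that $\varphi(\beta)-\varphi(\alpha)=\nu(\bb[k])$.  The linear
terms in \eqref{e:phi} contribute $\sum_i(l-i)c_i-k|\gamma|$ to this
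difference.  For the other terms, note that $\beta+\sigma$ is obtained
from $\alpha+\sigma$ by moving the last block to the front and adding
$n/m$ to every entry.  Only pairs consisting of an index $i\leq l-k$
and an index in the last block are affected.  Each such pair
contributes $0$ before the move and $\gamma_i$ after it, for a total of
$k|\gamma|$.  As $\sum_i(l-i)c_i=\nu(\bb[k])$, the claim follows.

Let $\rho=(\sigma_1,\ldots,\sigma_{l-k})$.  By (E4),
$E_\alpha=E^\rho_\gamma(z_1,\ldots,z_{l-k})$.  The first $k$ entries of
$\beta$ equal $\lfloor n/m\rfloor$, and the others are at least this
large.  So (E4), \eqref{e:wind} and Lemma~\ref{lem:shift} give
$F_\beta=z^{\cc}F^\rho_\gamma(z_{k+1},\ldots,z_l)$.  The Cauchy
identity in $l-k$ variables now yields
\[
\sum_\gamma t^{|\gamma|}E_\alpha(z)F_\beta(z^{-1})
=z^{-\cc}Z(z_1,\ldots,z_{l-k};z_{k+1}^{-1},\ldots,z_l^{-1})=z^{-\cc}K_k.
\]
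Since $(z^{-\cc}K_k)^*=z^{\bb[k]}K_k$, the proposition follows from
\eqref{e:LLT}, (E2) and \eqref{e:H-star}.
\end{proof}

\subsection{The stable identity and its polynomial part}

\begin{thm}\label{thm:stable}
For every $(m,n)$-frame $V$ of rank $k$ with unipotent reduction
$\bar u$, we have the identity of series of $\GL_{km}$ characters
\[
\widehat\Phi(V)=q^{\delta_{m,n}(k)}\,\eta_{m,n}(\ch(\bar u)).
\]
\end{thm}

\begin{proof}
By \eqref{e:delta},
$\delta_{m,n}(k'+k'')=\delta_{m,n}(k')+\delta_{m,n}(k'')+mnk'k''$.
Since $\Lambda$ is commutative, Proposition~\ref{prop:product} shows
that the map given in degree $k$ by $q^{-\delta_{m,n}(k)}\widehat\Phi$
is an algebra homomorphism.  By Proposition~\ref{prop:trivial} and
Corollary~\ref{cor:eta-G}, it agrees with $\eta_{m,n}$ on the
generators $G_k$.
\end{proof}

\begin{thm}\label{thm:blowup}
If the reduction $\bar u$ of an $(m,n)$-frame $V$ of rank $k$ has a
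single eigenvalue $c\in\FF^\times$, then
\[
\Phi(V)=q^{\delta_{m,n}(k)}\,\TT_{m,n}\ch(\bar u).
\]
\end{thm}

\begin{proof}
Replacing $x$ and $y$ with $c^{j_0}x$ and $c^{-i_0}y$ divides $u$ by
$c$ and changes neither side.  So we may assume that $\bar u$ is
unipotent.  Take polynomial parts in Theorem~\ref{thm:stable}.  By
Lemma~\ref{lem:pair} and Proposition~\ref{prop:eta}(ii), this gives the
identity in $km$ variables, and both sides are determined by their
values in $km$ variables.
\end{proof}

\section{Plane branches}\label{s:branches}

\subsection{Newton pairs}\label{ss:newton}

Let $R=\FF[[x,y]]\subseteq\Ocal$ be a plane branch with $\ord x>1$.
Then $y\neq0$.  Write $\ord x=dn$ and $\ord y=dm$ with $m,n$ coprime.
Define $\varpi$ and $u$ by \eqref{e:toric}, taking $\varpi=x$ if $n=1$,
and let $c\in\FF^\times$ be the constant term of $u$.  The \emph{toric
blow-up} of $R$ is the plane branch
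\[
R_1=\FF[[x_1,y_1]]\supseteq R,\qquad x_1=\varpi,\quad y_1=u-c.
\]
It has $\ord x_1=d$.

Repeat this construction until the first generator has order $1$.  The
process stops: a step with $n>1$ lowers $\ord x$, and an infinite run
of steps with $n=1$ would express $y$ as a power series in $x$, which
is impossible when $\ord x>1$ and $R$ has finite codimension.  In the
resulting list of pairs, repeatedly replace consecutive terms
$(m,1),(m',n')$ with $(m'+mn',n')$.  This leaves the \emph{Newton
pairs} $(m_1,n_1),\ldots,(m_g,n_g)$, with all $n_i>1$ and
$\ord x=n_1\cdots n_g$.

When there is a Puiseux expansion with characteristic terms
\[
x^{m_1/n_1}\bigl(c_1+x^{m_2/(n_1n_2)}(c_2+\cdots)\bigr),
\]
these are the pairs appearing in it.  In any characteristic, if
$\ord x\leq\ord y$, they carry the same information as the semigroup of
$R$ \cite{Cam}.  In particular, they are preserved under the good
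reductions of complex branches considered in \cite{CP1,CP2}.

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $R=\FF[[x,y]]\subseteq\Ocal$ be a plane branch over any finite
field, with Newton pairs $(m_1,n_1),\ldots,(m_g,n_g)$.  Let $N\geq1$,
and let $\delta$ be as in Definition~\ref{def:daha}.  Then
\[
\sum_{L\subseteq\Ocal^N\text{ standard}}t^{\dim\Ocal^N/L}\ch(L/xL)
=q^\delta\,\TT_{m_1,n_1}\cdots\TT_{m_g,n_g}\,G_N .
\]
\end{thm}

\begin{proof}
Denote the left side by $\Fcal(x,y)$.  If $\ord x=1$, then $R=\Ocal$.
The only standard module is $\Ocal^N$, and $\Fcal(x,y)=G_N$.

Otherwise, use the notation of \S\ref{ss:newton}.  Each standard
$R$-module $L$ generates a standard $R_1$-module $Q=R_1L$.  Given $Q$,
the filtration $V_i=x_1^iQ$ makes $V=\FF((s))^N$ an $(m,n)$-frame of
rank $dN$.  Its reduction is the action of $c+y_1$ on $Q/x_1Q$.  The
standard $R$-modules $L$ with $R_1L=Q$ are exactly the $x$-stable
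generating lattices of this frame.  By Theorem~\ref{thm:blowup}, their
total contribution to $\Fcal(x,y)$ is
\[
t^{\dim\Ocal^N/Q}\,q^{\delta_{m,n}(dN)}\,\TT_{m,n}\ch(Q/x_1Q).
\]
Summing over $Q$, we obtain
\[
\Fcal(x,y)=q^{\delta_{m,n}(dN)}\,\TT_{m,n}\,\Fcal(x_1,y_1).
\]
Iterate this relation.  The steps with $n=1$ are absorbed using
\eqref{e:merge} and the identity
$\delta_{m,1}(kn')+\delta_{m',n'}(k)=\delta_{m'+mn',n'}(k)$, which
follows from \eqref{e:delta}.
\end{proof}

\begin{cor}\label{cor:conj}
The Cherednik--Philipp conjecture \eqref{e:conj} holds for every plane
branch and every rank $N$.  In particular,
$\Hcal^{\mathrm{mot}}_{R,N}$ is obtained by setting $q=|\FF|$ in a
polynomial that depends only on $N$ and the Newton pairs of $R$.
\end{cor}

\begin{proof}
By \eqref{e:ch-hook}, $\ch(L/xL)[1-w]=(w;q)_{r(L)}$.  Substitute
$X=1-w$ in Theorem~\ref{thm:main}, divide by $(w;q)_N$, and set $w=-a$.
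\end{proof}

\begin{cor}
For $N=1$, the polynomial $\Hcal(q,t,a)$ that counts standard modules
satisfies $\Hcal(q,t,a)=(qt)^\delta\,\Hcal(t^{-1},q^{-1},a)$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:eta}(i), the operators $\TT_{m,n}$ are
symmetric in $v$ and $t$, and $G_1=h_1$ involves neither parameter.  So
$q^{-\delta}\Hcal$ is symmetric in $q^{-1}$ and $t$.
\end{proof}

\section{Relation to previous results}\label{s:previous}
\setcounter{subsection}{1}

For torus knots, which have one Newton pair, and for $N=1$, the
standard modules with a fixed set of orders form an affine space.  This
is due to Piontkowski \cite{Pio}.  Gorsky and Mazin \cite{GM} matched
these cells with rational Dyck paths, and the passage from paths to
$\Ecal$ is Mellit's shuffle theorem \cite{Mel}.  Gorsky, Mazin and
Oblomkov \cite{GMO} extended the cell decomposition to the generic
branches whose second and last Newton pair is $(1,d)$.  In our
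notation $\TT_{1,d}G_1=h_d$, so the right side of Theorem~\ref{thm:main}
for these branches is, up to $\omega$ and a power of $q$, the algebraic
side of the $(dm,dn)$ shuffle theorem.

In higher rank, Huang, Jiang and Oblomkov \cite{HJO} computed the
module counts for torus knots, and Huang, Lau and Ono \cite{HLO}
related the resulting series to the rational shuffle theorem.  This
setting corresponds to the frames with $\bar u=1$ in
Proposition~\ref{prop:trivial}.  For recent work connecting $\Ecal$
with torus links and affine Springer fibers, see Kim and Oh
\cite{KO1,KO2}.

For general branches, the sets of modules with fixed orders need not be
affine spaces \cite{CP1}.  Our proof avoids these sets.  It needs only
the count for a single blow-up, but it needs that count for every
unipotent class $\bar u$.

\begin{example}
Let $x=s^2$ and $y=s^3$.  For $N=1$, the standard modules are $\Ocal$
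and the $q$ modules $(1+cs)R$.  The left side of Theorem~\ref{thm:main}
is therefore $G_2+qt\,h_2$.  On the right side, $\delta=1$ and
\[
q\,\TT_{3,2}G_1=q\,\omega\nabla e_2=q\bigl(e_2+(v+t)h_2\bigr)=G_2+qt\,h_2 .
\]
The superpolynomial is $1+qt+aq$.
\end{example}

\begin{example}
Let $x=s^4$ and $y=s^6+s^{7+2j}$, with $q$ odd.  The Newton pairs are
$(3,2)$ and $(2j+1,2)$.  Since
$\TT_{2j+1,2}G_1=\omega\nabla^je_2$, Theorem~\ref{thm:main} gives, for
$N=1$,
\[
\sum_Lt^{\dim\Ocal/L}\ch(L/xL)
=q^{8+j}\,\TT_{3,2}\Bigl(t^jh_2+v\,\frac{v^j-t^j}{v-t}\,G_2\Bigr).
\]
The first term comes from the generic branch with $j=0$.  The second
comes from modules of rank two over the cusp in the previous example.
\end{example}

\end{document}
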